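# The Burns–Krantz theorem holds on every smoothly bounded domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Omega\subset\mathbb C^d$ be a bounded domain with an interior ball at $p\in\partial\Omega$. We prove that a holomorphic self-map with $f(z)=z+o(|z-p|^3)$ as $z\to p$ non-tangentially is the identity. For automorphisms, $o(|z-p|^2)$ suffices. Both exponents are optimal. This proves the Burns–Krantz conjecture for pseudoconvex domains of finite type, and shows that neither pseudoconvexity nor finite type is needed. We also obtain the optimal exponents under an interior cone condition, and a dimension-free Harnack-type inequality for self-maps of arbitrary complex manifolds.

## 1. Introduction

By Cartan's uniqueness theorem, a holomorphic self-map of a bounded domain that agrees with the identity to first order at an interior point is the identity. Burns and Krantz [BK] proved a boundary version: if $\Omega$ is smoothly bounded and strongly pseudoconvex, $p\in\partial\Omega$, and $f(z)=z+o(|z-p|^3)$ as $z\to p$, then $f=\mathrm{id}$.

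In the disc, the cases of boundary equality in the Schwarz lemma are now well understood, through the work of Bracci, Kraus and Roth [BKR] and of Gumenyuk, Kourou, Moucha and Roth [GKMR]. In several variables the central problem has been the following conjecture, attributed to Burns and Krantz ([H1, p. 312], [Z, Conjecture 1.3]).

**Conjecture.** *Let $\Omega$ be a bounded pseudoconvex domain of finite type and $p\in\partial\Omega$. There is a number $m$, depending on the geometry of $\partial\Omega$ at $p$, such that every holomorphic self-map with $f(z)=z+o(|z-p|^m)$ is the identity.*

### Previous results

- **Strongly pseudoconvex points.** Huang [H3] localized the theorem of [BK]. Baracco, Zaitsev and Zampieri [BZZ] proved non-tangential versions and versions for corners.
- **Convex domains.** Huang [H3] proved the conjecture for convex domains, with $m$ larger than five times the line type. Zimmer [Z] obtained $m=4$ for all convex domains with $C^2$ boundary. Recently Lou, Qiao, Wang and Zhong [LQWZ] reached $m=3$ for convex domains with $C^{1,\alpha}$ boundary. They also proved Zimmer's conjecture that every boundary point of a bounded convex domain has a finite exponent determined by its tangent cone.
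- **Special domains.** Results are known for certain fibered domains [FR], for the polydisc and symmetrized bidisc [Zw], and for some non-smooth complex ellipsoids [Ch]. See [LQWZ, Ch] for further references.
- **Automorphisms.** The exponent $2$ is known at strongly pseudoconvex points [H2]. Finite jet determination is known for real-analytic boundaries [BER, LM], with 2-jets in $\mathbb C^2$ [ELZ]. Zimmer [Z] obtained a finite exponent under an interior cone condition, assuming a suitable invariant Kähler metric of bounded curvature.

I know of no earlier result giving any finite exponent for self-maps of general pseudoconvex domains of finite type, even in $\mathbb C^2$.

### New results

Write $\delta(z)=\operatorname{dist}(z,\partial\Omega)$. A relation holds as $z\to p$ *non-tangentially* if it holds as $z\to p$ in each region $\{z\in\Omega:|z-p|\le N\delta(z)\}$. We say that $\Omega$ has an *interior ball* at $p\in\partial\Omega$ if $p$ lies on the boundary of an open ball contained in $\Omega$. This holds at every $C^2$ boundary point.

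**Theorem 1.** *Let $\Omega\subset\mathbb C^d$ be a bounded domain with an interior ball at $p\in\partial\Omega$, and let $f:\Omega\to\Omega$ be holomorphic.*

*(a) If $f(z)=z+o(|z-p|^3)$ as $z\to p$ non-tangentially, then $f=\mathrm{id}$.*

*(b) If $f$ is an automorphism and $f(z)=z+o(|z-p|^2)$ as $z\to p$ non-tangentially, then $f=\mathrm{id}$.*

*Both statements remain true with $\mathbb C^d$ replaced by any complex Banach space.*

Thus the conjecture holds with $m=3$. The last sentence covers every boundary point of the unit ball of every complex Banach space. In particular it covers all bounded symmetric domains in their standard realizations, and all convex complex ellipsoids.

**Theorem 2.** *Let $\Omega\subset\mathbb C^d$ be a bounded domain and $p\in\partial\Omega$.*

*(a) If $\partial\Omega$ is $C^{1,\alpha}$ near $p$ for some $\alpha>0$, the conclusions of Theorem 1 hold.*

*(b) If $\Omega$ contains a truncated open circular cone with vertex $p$ and half-angle $\varphi\in(0,\pi/2]$, they hold with the exponents $3$ and $2$ replaced by $1+\pi/\varphi$ and $1+\pi/(2\varphi)$.*

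Part (b) applies at every boundary point of every bounded Lipschitz domain. In Theorems 1 and 2, $o$ cannot be replaced by $O$, for any $d$ and $\varphi$ (Section 4.4).

**Corollary 3.** *Let $\Omega\subset\mathbb C^d$ be a bounded domain with an interior ball at $p$, and let $\Phi,\Psi:\Omega\to\Omega'\subset\mathbb C^d$ be biholomorphisms. If $\Phi'$ has an invertible non-tangential limit at $p$ and $\Psi-\Phi=o(|z-p|^2)$ non-tangentially, then $\Phi=\Psi$.*

So on any smoothly bounded domain, an automorphism that extends to a diffeomorphism of the closure is determined by its 2-jet at any one boundary point.

The underlying estimate has an invariant form. On a connected complex manifold $M$, let $c_M$ and $K_M$ be the Carathéodory and Kobayashi pseudodistances, normalized by $K_{\mathbb D}(0,\zeta)=\operatorname{artanh}|\zeta|$. Let
$$\ell_M(a,z)=\inf\{\operatorname{artanh}|\zeta| : g:\mathbb D\to M\text{ holomorphic},\ g(0)=a,\ g(\zeta)=z\}$$
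be the Lempert function.

**Theorem 4.** *Let $f:M\to M$ be holomorphic and put $D_f(a)=\sup\{K_M(w,f(w)):K_M(a,w)<1\}$. Then for all $a,z\in M$,*
$$\tanh c_M(z,f(z))\le 300\,e^{4\ell_M(a,z)}D_f(a).$$
*If $f$ is an automorphism, then $\tanh c_M(z,f(z))\le C e^{2\ell_M(a,z)}D_f(a)$ with an absolute constant $C$.*

Inequalities of the first kind were known for the disc [CS] and, with constants depending on the dimension, for convex domains [LQWZ]. The exponential factor is the same as in the Golusin-type Harnack inequality for hyperbolic distortion used in [GKMR, Section 3].

Finally, we treat maps with an interior fixed point.

**Theorem 5.** *Let $\Omega\subset\mathbb C^d$ be a bounded domain with an interior ball at $p$. If a holomorphic self-map $f$ has a fixed point in $\Omega$ and*
$$f(z)=z+o\left(\frac{|z-p|^2}{\log(1/|z-p|)}\right)$$
*as $z\to p$ non-tangentially, then $f=\mathrm{id}$.*

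For $d\ge2$ the power $2$ is optimal. On smooth strongly pseudoconvex domains the logarithm is unnecessary, by work of Huang and Rong (see [R]). I do not know whether it can be removed in general.

### Method

Following [Z] and [LQWZ], we reduce boundary rigidity to a quantitative statement: a map that is close to the identity on a small ball is close to the identity elsewhere. Those papers use complex geodesics to treat general self-maps. We use the composition operator $Th=h\circ f$ on bounded holomorphic functions.

For $t\ge0$ the operator $e^{t(T-I)}$ is a contraction. If $f$ moves the points of a ball by at most $\varepsilon$ times its radius, then on a smaller ball $e^{t(T-I)}h$ also stays bounded for *complex* $t$ of size comparable to $1/\varepsilon$. The three-lines theorem interpolates between these two facts.

The ingredients have classical origins. The use of iterates goes back to Cartan. Cauchy estimates on shrinking balls are standard for near-identity maps in averaging theory [N]. The interpolation is of the kind found in the Bernstein–Siciak theory of separately analytic functions [JP]. The gain for automorphisms, where time runs in both directions, mirrors the difference between Markov's endpoint inequality and Bernstein's interior inequality for polynomials.

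## 2. The local estimate

In Sections 2 and 3, $M$ is a connected complex manifold or a domain in a complex Banach space, and $f:M\to M$ is holomorphic. Put $\|h\|_E=\sup_E|h|$. On the Banach space $H^\infty(M)$ of bounded holomorphic functions define
$$Th=h\circ f,\qquad A=T-I .$$
Then $\|T\|\le1$ and $\|A\|\le2$. For a set $E\subset M$ and a number $\eta>0$, consider the condition
$$\|A^kh\|_E\le(k\eta)^k\|h\|_M\qquad\text{for all }h\in H^\infty(M),\ k\ge1. \tag{1}$$

**Lemma 6.** *Let $\varepsilon>0$.*

*(a) Suppose that $M$ is a domain in a Banach space, $B(a,r)\subset M$, and $|f(z)-z|\le\varepsilon r$ on $B(a,r)$. Then (1) holds with $E=B(a,r/2)$ and $\eta=4\varepsilon$.*

*(b) If $D_f(a)\le\varepsilon$, then (1) holds with $E=\{w:K_M(a,w)<1/2\}$ and $\eta=10\varepsilon$.*

*Proof.* (a) Fix $k$. If $2k\varepsilon\ge1$, the estimate follows from $\|A\|\le2$. Otherwise put $\sigma=r/(2k)$, so that $\varepsilon r<\sigma$.

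Let $u\in H^\infty(M)$, $0<s\le r-\sigma$ and $z\in B(a,s)$. Then $f(z)\in B(z,\sigma)\subset B(a,s+\sigma)$. The Schwarz lemma for $u-u(z)$ on $B(z,\sigma)$ gives
$$|u(f(z))-u(z)|\le2\|u\|_{B(a,s+\sigma)}\frac{|f(z)-z|}{\sigma}.$$
Hence
$$\|Au\|_{B(a,s)}\le4k\varepsilon\,\|u\|_{B(a,s+\sigma)}.$$
Apply this successively to $u=A^{k-1}h,\dots,h$, with $s=r/2,\ r/2+\sigma,\dots,r-\sigma$.

(b) Put $U_s=\{w:K_M(a,w)<s\}$ and $\sigma=1/(2k)$. If $4k\varepsilon\ge1$, the estimate again follows from $\|A\|\le2$. Otherwise choose $\varepsilon'\in(\varepsilon,\sigma/2)$.

Let $0<s\le1-\sigma$ and $w\in U_s$. By the definition of $K_M$, there are points $w=w_0,\dots,w_n=f(w)$ and holomorphic maps $g_i:\mathbb D\to M$ with
$$g_i(0)=w_{i-1},\qquad g_i(\zeta_i)=w_i,\qquad \sum_i\operatorname{artanh}|\zeta_i|<\varepsilon'.$$
Put $\tau=\tanh(\sigma/2)\ge2\sigma/5$. Then $|\zeta_i|<\tau$ and $g_i(\tau\mathbb D)\subset U_{s+\sigma}$. By the Schwarz lemma,
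$$|u(w_i)-u(w_{i-1})|\le2\|u\|_{U_{s+\sigma}}|\zeta_i|/\tau .$$
Summing over $i$ and letting $\varepsilon'\downarrow\varepsilon$ gives $\|Au\|_{U_s}\le10k\varepsilon\|u\|_{U_{s+\sigma}}$. Iterate as in (a). ∎

## 3. Propagation along an analytic disc

**Proposition 7.** *Assume (1). Let $0<\kappa<1$, and let $g:\mathbb D\to M$ be holomorphic with $g(\{|\zeta|\le\kappa\})\subset E$. Put*
$$\omega(\zeta)=\min\left\{1,\frac{\log(1/|\zeta|)}{\log(1/\kappa)}\right\}.$$
*Then for all $h\in H^\infty(M)$ and $\zeta\in\mathbb D$,*
$$|(Ah)(g(\zeta))|\le\frac{30\,\eta}{\omega(\zeta)^2}\,\|h\|_M. \tag{2}$$
*If $f$ is an automorphism, then, with an absolute constant $C_0$,*
$$|(Ah)(g(\zeta))|\le\frac{C_0\,\eta}{\omega(\zeta)}\,\|h\|_M. \tag{3}$$

In both proofs we normalize $\|h\|_M=1$.

### Proof of (2)

The operator $S_t=e^{tA}$ is an entire function of $t$. For $t\ge0$,
$$\|S_t\|=e^{-t}\|e^{tT}\|\le1. \tag{4}$$
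By (1) and the inequality $k^k\le e^kk!$,
$$\|S_th\|_E\le\sum_{k\ge0}(e\eta|t|)^k\le2\qquad\text{for } t\in\mathbb C,\ |t|\le\frac1{2e\eta}. \tag{5}$$

Put $R=1/(15\eta)$ and
$$G(\zeta,\theta)=\big(S_{R\sin^2\theta}\,h\big)(g(\zeta)),\qquad(\zeta,\theta)\in\mathbb D\times\mathbb C .$$
This function is holomorphic. For $|\operatorname{Im}\theta|\le1$ we have
$$|R\sin^2\theta|\le R\cosh^2 1<\frac1{2e\eta}.$$
In particular $G$ is bounded on $\mathbb D\times\{|\operatorname{Im}\theta|\le1\}$, since $\|S_t\|\le e^{2|t|}$. By (4) and (5),
$$|G|\le1\ \text{ on }\mathbb D\times\mathbb R,\qquad |G|\le2\ \text{ on }\{|\zeta|\le\kappa\}\times\{|\operatorname{Im}\theta|\le1\}. \tag{6}$$

We claim that
$$|G(\zeta,\theta)|\le2\qquad\text{whenever }|\operatorname{Im}\theta|<\omega(\zeta). \tag{7}$$
For $|\zeta|\le\kappa$ this is part of (6). So let $\kappa<|\zeta|<\rho<1$, $x\in\mathbb R$ and $y\in[-1,1]$. On the strip $0\le\operatorname{Re}s\le1$ consider the bounded holomorphic function
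$$F(s)=G\left(\rho\,\frac{\zeta}{|\zeta|}\Big(\frac\kappa\rho\Big)^{s},\ x+isy\right).$$
On $\operatorname{Re}s=0$ the second argument is real. On $\operatorname{Re}s=1$ the first argument has modulus $\kappa$ and the second has imaginary part $y$. By (6) and the three-lines theorem, $|F|\le2$ on the strip.

At the point $s_\rho=\log(\rho/|\zeta|)/\log(\rho/\kappa)\in(0,1)$ this reads $|G(\zeta,x+is_\rho y)|\le2$. Since $s_\rho\to\omega(\zeta)$ as $\rho\to1$, the claim (7) follows.

Finally,
$$G(\zeta,\theta)=h(g(\zeta))+R\,(Ah)(g(\zeta))\,\theta^2+O(\theta^4).$$
Cauchy's inequality on the disc $|\theta|<\omega(\zeta)$ gives $R\,|(Ah)(g(\zeta))|\le2/\omega(\zeta)^2$. This is (2). ∎

### Proof of (3)

Now $T$ is an invertible isometry. For an absolutely convergent Fourier series $u(\theta)=\sum_{n\in\mathbb Z}\hat u(n)e^{in\theta}$, put
$$\|u\|_W=\sum_n|\hat u(n)|,\qquad u(T)=\sum_n\hat u(n)T^n.$$
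The map $u\mapsto u(T)$ is an algebra homomorphism, and $\|u(T)\|\le\|u\|_W$. It sends $m(\theta)=e^{i\theta}-1$ to $A$.

Let $0<\lambda\le2$, and let $u$ be a $2\pi$-periodic $C^1$ function supported in $\{|m|\le2\lambda\}$. This set meets $[-\pi,\pi]$ in measure at most $2\pi\lambda$. By Cauchy–Schwarz and Parseval,
$$\|u\|_W^2\le\sum_{n\in\mathbb Z}\frac1{1+\lambda^2n^2}\cdot\frac1{2\pi}\int_{-\pi}^{\pi}\big(|u|^2+\lambda^2|u'|^2\big)\,d\theta
\le(\lambda+\pi)\big(\|u\|_\infty^2+\lambda^2\|u'\|_\infty^2\big).$$
Hence
$$\|u\|_W\le3\big(\|u\|_\infty+\lambda\|u'\|_\infty\big). \tag{8}$$

Fix a smooth function $\psi:[0,\infty)\to[0,1]$, supported in $[1/2,2]$, with $\sum_{j\in\mathbb Z}\psi(2^js)=1$ for $s>0$. For $\lambda\in\Lambda=\{2,1,\frac12,\frac14,\dots\}$ and integers $k\ge0$, define the smooth periodic function
$$u_{\lambda,k}=m^{1-k}\,\psi(|m|/\lambda),$$
understood to vanish near the zeros of $m$. On its support, $\lambda/2\le|m|\le2\lambda$. Therefore
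$$|u_{\lambda,k}|\le2\lambda(2/\lambda)^k,\qquad|u'_{\lambda,k}|\le(k+1+2\|\psi'\|_\infty)(2/\lambda)^k.$$
By (8) there is an absolute constant $C_1$ such that
$$\|u_{\lambda,k}\|_W\le C_1\lambda\,(4/\lambda)^k. \tag{9}$$

In particular $\sum_{\lambda\in\Lambda}u_{\lambda,0}$ converges in $\|\cdot\|_W$. Its pointwise sum is $m$. Thus
$$Ah=\sum_{\lambda\in\Lambda}h_\lambda,\qquad\text{where } h_\lambda=u_{\lambda,0}(T)h\ \text{ and }\ \|h_\lambda\|_M\le C_1\lambda .$$
Since $h_\lambda=A^k u_{\lambda,k}(T)h$, conditions (1) and (9) give
$$\|h_\lambda\|_E\le C_1\lambda\,(4k\eta/\lambda)^k\qquad(k\ge0),$$
with $0^0=1$. The choice $k=\lfloor\lambda/(4e\eta)\rfloor$ yields
$$\|h_\lambda\|_E\le eC_1\lambda\,e^{-\lambda/(4e\eta)}.$$

Hadamard's three-circles theorem for $h_\lambda\circ g$ now gives
$$|h_\lambda(g(\zeta))|\le eC_1\lambda e^{-b\lambda},\qquad b=\frac{\omega(\zeta)}{4e\eta}.$$
Because $\lambda e^{-b\lambda}\le2\int_{\lambda/2}^{\lambda}e^{-bs}\,ds$, the sum over $\lambda\in\Lambda$ is at most $2eC_1/b$. This proves (3) with $C_0=8e^2C_1$. ∎

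### Proof of Theorem 4

Let $g:\mathbb D\to M$ be holomorphic with $g(0)=a$ and $g(\zeta)=z$. Since $1/e<\tanh(1/2)$, Lemma 6(b) allows us to apply Proposition 7 with $\kappa=1/e$ and any $\eta>10D_f(a)$. For this $\kappa$,
$$\omega(\zeta)\ge1-|\zeta|\ge e^{-2\operatorname{artanh}|\zeta|}.$$
Moreover, $\tanh c_M(z,f(z))$ is the supremum of $|(Ah)(z)|$ over all $h$ with $\|h\|_M\le1$ and $h(z)=0$. Use (2) or (3) and take the infimum over $g$ and $\zeta$. ∎

## 4. Boundary rigidity

In this section, **$\nu=2$ for general self-maps and $\nu=1$ for automorphisms.** Let $\mathbb H=\{w\in\mathbb C:\operatorname{Re}w>0\}$.

### 4.1. A general criterion

Let $\Omega$ be a bounded domain in a complex Banach space, $p\in\partial\Omega$ and $\beta>0$. A *$\beta$-disc at $p$* is a holomorphic map $\gamma:\mathbb H\to\Omega$ such that, for some constants $c,C>0$,
$$|\gamma(w)-p|\le C|w|^\beta\quad(w\in\mathbb H),\qquad\delta(\gamma(t))\ge ct^\beta\quad(0<t\le1). \tag{10}$$
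Fix $b\in(0,c/2]$. For a holomorphic self-map $f$ and $0<t\le1$, put
$$r_t=bt^\beta,\qquad\varepsilon_t=\frac1{r_t}\sup_{z\in B(\gamma(t),r_t)}|f(z)-z|.$$

**Proposition 8.** *Suppose that*
$$\liminf_{t\to0}\ \varepsilon_t/t^\nu=0. \tag{11}$$
*Then $f\circ\gamma=\gamma$. If $\Omega\subset\mathbb C^d$, then $f=\mathrm{id}$.*

*Condition (11) holds whenever $f(z)=z+o(|z-p|^{1+\nu/\beta})$ as $z\to p$ non-tangentially.*

*Proof.* On $B(\gamma(t),r_t)$ we have $\delta(z)\ge ct^\beta/2$ and $|z-p|\le(C+c)t^\beta$. So these balls lie in one non-tangential region, and the last assertion follows.

*Step 1: $f$ fixes the disc.* Define $g_t:\mathbb D\to\Omega$ by
$$g_t(\zeta)=\gamma\left(t\,\frac{1+\zeta}{1-\zeta}\right).$$
For $|\zeta|\le1/2$ we have $|g_t(\zeta)-p|\le C(3t)^\beta$. By the Schwarz lemma,
$$|g_t(\zeta)-\gamma(t)|\le4C(3t)^\beta|\zeta|\qquad(|\zeta|\le1/2).$$
Hence there is $\kappa\in(0,1/2)$, independent of $t$, such that $g_t(\{|\zeta|\le\kappa\})\subset B(\gamma(t),r_t/2)$.

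Fix $w\in\mathbb H$. Then $\gamma(w)=g_t(\zeta_t)$ with $\zeta_t=(w-t)/(w+t)$, and
$$\log(1/|\zeta_t|)=2t\operatorname{Re}(1/w)+O(t^2)\qquad(t\to0).$$
So $\omega(\zeta_t)\ge c_wt$ for small $t$, with $c_w>0$. Lemma 6(a), applied with any $\varepsilon>\varepsilon_t$, and Proposition 7 give
$$|h(f(\gamma(w)))-h(\gamma(w))|\le C_w\,\frac{\varepsilon_t}{t^\nu}\,\|h\|_\Omega$$
for all small $t$ and all $h\in H^\infty(\Omega)$, with $C_w$ independent of $t$. By (11) the left side is zero. Continuous linear functionals are bounded on $\Omega$ and separate points, so $f(\gamma(w))=\gamma(w)$.

*Step 2: the derivative along the disc* (compare [H3, Theorem 2.2]). Let $\Omega\subset\mathbb C^d$ and put $L(w)=f'(\gamma(w))$. By Step 1, $L(w)^n$ is the derivative of the iterate $f^n$ at $\gamma(w)$. By Cauchy's estimate it is bounded in $n$, for each fixed $w$. So the eigenvalues of $L(w)$ lie in $\overline{\mathbb D}$, and
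$$v(w)=d-\operatorname{Re}\operatorname{tr}L(w)$$
is a non-negative harmonic function on $\mathbb H$.

Cauchy's estimate on $B(\gamma(t),r_t)$ gives $\|L(t)-I\|\le\varepsilon_t$. By Harnack's inequality in $\mathbb H$,
$$v(1)\le v(t)/t\le d\,\varepsilon_t/t\qquad(0<t\le1).$$
Since $\nu\ge1$, condition (11) forces $v(1)=0$. Thus every eigenvalue of $L(1)$ equals $1$. The powers of $L(1)$ are bounded, so it has no nontrivial Jordan block, and $L(1)=I$. Cartan's uniqueness theorem at the fixed point $\gamma(1)$ gives $f=\mathrm{id}$. ∎

Note that (11) only involves a single sequence of balls, and that $b$ may be arbitrarily small.

### 4.2. Proof of Theorem 1

We work in an arbitrary complex Banach space. After a translation and a dilation, $B(0,1)\subset\Omega$ and $|p|=1$. For a vector $x$ with $|x|<1/2$, define
$$\gamma_x(w)=\zeta p+(1-\zeta)^2x,\qquad\zeta=\frac1{1+w},\quad w\in\mathbb H.$$
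We have $1-|\zeta|^2>|1-\zeta|^2$, hence $1-|\zeta|>|1-\zeta|^2/2$. Therefore $\gamma_x(\mathbb H)\subset B(0,1)$. Moreover $|\gamma_x(w)-p|\le2|w|$, and $1-|\gamma_x(t)|\ge t/4$ for $0<t\le1$.

So $\gamma_x$ is a $1$-disc at $p$. By Proposition 8, $f$ fixes $\gamma_x(1)=p/2+x/4$. These points fill an open ball, so $f=\mathrm{id}$ by the identity theorem. ∎

### 4.3. Proofs of Theorem 2 and Corollary 3

*Proof of Theorem 2.* By Proposition 8 it suffices to find a $\beta$-disc at $p$, with $\beta=1$ in (a) and $\beta=2\varphi/\pi$ in (b).

(a) We may assume $\alpha<1$. The intersection of $\Omega$ with the complex normal line at $p$ contains a Jordan domain with $C^{1,\alpha}$ boundary passing through $p$. Let $\gamma$ map $\mathbb H$ conformally onto it, with $\gamma(0)=p$. By the Kellogg–Warschawski theorem [P, Section 3.3], $\gamma'$ extends continuously to $0$ with $\gamma'(0)\ne0$. The vector $\gamma'(0)$ points along the inner normal of $\Omega$. So (10) holds with $\beta=1$.

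(b) Let the cone have unit axis vector $v$ and be truncated at radius $r$. Take
$$\gamma(w)=p+r\left(\frac{w}{1+w}\right)^{\beta}v .$$
Since $w/(1+w)\in\mathbb H\cap\mathbb D$, the map $\gamma$ takes values in the cone. For $0<t\le1$ the point $\gamma(t)$ lies on the axis, at distance comparable to $t^\beta$ from the boundary of the cone. So (10) holds. ∎

*Proof of Corollary 3.* After composing both maps with a linear map, we may assume that $\Phi'\to I$ non-tangentially. Let $z\to p$ in a fixed non-tangential region. The closed balls $\overline B(z,\delta(z)/2)$ lie in a larger such region. So eventually $\|\Phi'-I\|\le1/2$ on this ball, and $|\Psi(z)-\Phi(z)|\le\delta(z)/4$.

The map $y\mapsto y-\Phi(y)+\Psi(z)$ is then a contraction of the ball into itself. Its fixed point $y$ satisfies $\Phi(y)=\Psi(z)$ and $|y-z|\le2|\Psi(z)-\Phi(z)|$. Hence $\Phi^{-1}(\Psi(z))=z+o(|z-p|^2)$ non-tangentially, and Theorem 1(b) applies. ∎

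### 4.4. Sharpness

The following examples are variants of the classical ones in the disc.

*The ball.* Identify the Siegel domain $\{(W,Z)\in\mathbb C\times\mathbb C^{d-1}:\operatorname{Re}W>|Z|^2\}$ with the unit ball by
$$z=e_1+\frac{(-2,\,2Z)}{W+1}.$$
The self-map $(W,Z)\mapsto(W+1/W,Z)$ multiplies $z-e_1$ by $1+O(|W|^{-2})$. The automorphism $(W,Z)\mapsto(W+i,Z)$ multiplies it by $1+O(|W|^{-1})$. Since $1/|W|=O(|z-e_1|)$ as $z\to e_1$, these maps are $z+O(|z-e_1|^3)$ and $z+O(|z-e_1|^2)$, respectively.

*Cones.* Let $S=\{z\in\mathbb C:0<|z|<1,\ |\arg z|<\varphi\}$. With $s=z^{\pi/(2\varphi)}$, the function $W=1/s-s$ maps $S$ conformally onto $\mathbb H$. In the coordinate $s$, the maps $W\mapsto W+1/W$ and $W\mapsto W+i$ are $s+O(s^3)$ and $s+O(s^2)$ near $0$. On $S$ they are therefore
$$z+O(|z|^{1+\pi/\varphi})\qquad\text{and}\qquad z+O(|z|^{1+\pi/(2\varphi)}).$$
Their products with the identity give the required examples on $S\times\mathbb D^{d-1}$, which contains a truncated cone of half-angle $\varphi$ at the origin.

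*Interior fixed points.* For $d\ge2$, the self-map $(z_1,z')\mapsto(z_1,z_1z')$ of the unit ball fixes $0$ and equals $z+O(|z-e_1|^2)$.

## 5. Proof of Theorem 5

Normalize so that $B(0,1)\subset\Omega$ and $|p|=1$. Let $f(q)=q$ and put $J_n=\det(f^n)'$. By the Cartan–Carathéodory theorem [K, Section 5.5], $|J_1(q)|\le1$, with equality only if $f$ is an automorphism. In that case Theorem 1(b) applies. So assume $|J_1(q)|<1$; we derive a contradiction. Below, $C$ denotes constants independent of $n$ and $t$.

Kobayashi balls centred at $q$ are mapped into themselves by $f$ and form a neighbourhood basis at $q$. On a sufficiently small one, the chain rule gives $|J_n|\le e^{-c_1n}$ with $c_1>0$. By Cauchy's estimate, $|J_n(z)|\le C\delta(z)^{-d}$ on $\Omega$. Applying the three-circles theorem along a finite chain of balls, we obtain $c_2>0$ with
$$|J_n|\le Ce^{-c_2n}\quad\text{on }\overline B(0,1/2).$$

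For $0<t<1/4$, apply the three-circles theorem to $\zeta\mapsto J_n(\zeta p)$ with radii $1/2$, $1-t$ and $1-t/2$. The weight of the inner circle is at least $t/2$. So at $a_t=(1-t)p$,
$$|J_n(a_t)|\le Ct^{-d}e^{-c_2nt/2}.$$
Choose
$$n=n(t)=\left\lceil\frac{2(d+1)\log(1/t)}{c_2t}\right\rceil .$$
Then $|J_n(a_t)|\le Ct\to0$ as $t\to0$.

On the other hand, put $r=t/2$ and $\varepsilon=r^{-1}\sup_{B(a_t,r)}|f-\mathrm{id}|$. By hypothesis $\varepsilon=o(t/\log(1/t))$, so $n\varepsilon\to0$. Each application of $f$ moves a point of $B(a_t,r)$ by at most $\varepsilon r$. For small $t$, the points $f^j(a_t)$ with $0\le j\le n$ therefore lie in $B(a_t,r/2)$. There $\|f'-I\|\le2\varepsilon$ by Cauchy's estimate. Hence
$$|J_n(a_t)|\ge(1-2\varepsilon)^{dn}\to1,$$
a contradiction. ∎
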